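\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\sk}{\overline{\nabla}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\Nb}{\mathbf{N}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{note}[prop]{Remark}
\begin{document}

\title[Long cycles of words]{Long cycles of words in random permutations and the Kingman simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
We determine the limit law of the long cycles of an arbitrary word in independent random permutations. The limit is a measure on the Kingman simplex
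\[
\sk=\Bigl\{x=(x_1,x_2,\dots)\colon x_1\ge x_2\ge\dots\ge0,\ \sum_j x_j\le1\Bigr\},
\]
which is compact under coordinatewise convergence. For $\pi\in\Sy_n$ let $x(\pi)\in\sk$ list the cycle lengths of $\pi$, divided by $n$, in decreasing order. If $\pi$ is uniform, then $x(\pi)$ converges in law to the Poisson--Dirichlet measure $\PD=\PD(0,1)$ \cite{VS}.

For $d\ge1$ define a measure $\PD_d$ as follows. Take $x$ with law $\PD$ and independent uniform residues $U_1,U_2,\dots$ modulo $d$. Break each $x_j$ into $\gcd(U_j,d)$ equal parts and rank all the parts. Thus $\PD_1=\PD$.

Every element $w\ne1$ of the free group $F_k$ can be written uniquely as $u^d$, where $d\ge1$ and $u$ is not a proper power. We call $u$ the \emph{root} and $d$ the \emph{exponent} of $w$.

We also treat free products $\Gamma=G_1*\dots*G_k$ of arbitrary groups. A sequence of random homomorphisms $\rho\colon\Gamma\to\Sy_n$ is called a \emph{free model} if
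\begin{itemize}
\item the restrictions $\rho_i$ of $\rho$ to the factors are independent, and the law of each is invariant under conjugation in $\Sy_n$;
\item for each $g\in G_i\setminus\{1\}$, the proportion of points fixed by $\rho_i(g)$ tends to zero in probability.
\end{itemize}
A family $u_1,\dots,u_m\in\Gamma$ is \emph{admissible} if no member is a proper power or is conjugate into a factor, and the $2m$ elements $u_s^{\pm1}$ are pairwise non-conjugate.

\smallskip
{\bf Main theorem.}
{\em {\rm(1)} Let $\sigma_1,\dots,\sigma_k$ be independent uniform elements of $\Sy_n$, and let $w\ne1$ be a word of exponent $d$. As $n\to\infty$, the point $x(w(\sigma_1,\dots,\sigma_k))$ converges in law to $\PD_d$. In particular, the limit is $\PD$ whenever $w$ is not a proper power;

{\rm(2)} For finitely many such words, with no root conjugate to another root or to its inverse, the convergence is joint and the limits are independent;

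{\rm(3)} For any free model $\rho$, any admissible family $u_1,\dots,u_m$ and any $d_1,\dots,d_m\ge1$, the vector $\bigl(x(\rho(u_s^{d_s}))\bigr)_{s\le m}$ converges in law to $\PD_{d_1}\otimes\dots\otimes\PD_{d_m}$.}

\smallskip
Part (1) is the counterpart for long cycles of a theorem of Nica \cite{Ni}, by which the limit law of the number of cycles of a fixed length depends only on the exponent of the word. Linial and Puder \cite{LP} raised the question of how other statistics of uniform permutations behave for words. Short cycles are by now well understood: see \cite{PP,HP} for uniform permutations, \cite{KM} for conjugation invariant ones, and \cite{PZ} for free products.

For long cycles, the limit laws known to us concern special words whose distribution is nearly uniform on the symmetric group or on a coset of the alternating group. Primitive words give exactly uniform permutations. Character estimates handle the commutator \cite{GS} and products of two words in disjoint sets of letters \cite{LST}. The closest earlier result is Gamburd's theorem \cite{Ga} on the product of two permutations with all cycles of prescribed lengths, which was extended in \cite{CP,BCP}. It is a statement about the single element $g_1g_2$ of a free product. These methods give finer information than ours where they apply, but they depend on the special form of the word.

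Our plan resembles Petrov's construction of diffusions in $\sk$ \cite{Pe}. There, a reversible chain at level $n$ is studied through its action on factorial monomial functions, which are, up to normalization, the probabilities of finite samples. The down operator multiplies each of these functions by an explicit factor, and the Kingman theorem converts statements about samples into statements on $\sk$. We study a chain whose stationary cycle structure is unknown, in order to find that structure. The chain conjugates one factor by a transposition. We compute its action on samples, and then use the down operator to show that only one coherent system is compatible with this action.

In \cite{Pe} the action is computed exactly for each $n$. Here an asymptotic statement takes the place of that computation: the different strands of the word passing through a typical point belong to independent parts of the long cycles. This is our main new step. It rests on a first moment count of the kind used in \cite{Bo,BS}, on the random order entropy method of \cite{Ra}, and on the equality case of Shearer's inequality \cite{CGFS}. The link between transpositions and $\PD$ is familiar from \cite{DMZZ,Sch}, although we do not use the theorems proved there. Our samples are labelled versions of the virtual permutations of \cite{KOV}.

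In \S\ref{s1} we define samples and give a criterion for a coherent system to be uniform.

In \S\ref{s2} we represent the cycles of words by strands and find how the chain acts on them.

In \S\ref{s3} we prove the independence statement.

In \S\ref{s4} we pass to the limit and prove the Main theorem.

In \S\ref{s5} we identify the limit of the chain itself and discuss the words that are excluded.

\section{Samples and coherent systems}\label{s1}
\subsection{Notation}\label{s1.1}
Permutations are composed from right to left, and $[n]=\{1,\dots,n\}$. The distance between two laws on a finite set is their total variation distance.

Let $\nabla\subset\sk$ consist of the points with coordinate sum one. Making $r$ independent draws from $x\in\nabla$ and recording which draws agree, we get a random partition of $[r]$. A given partition with block sizes $\lambda_1,\dots,\lambda_p$ has probability
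\[
\m_\lambda(x)=\sum_{j_1,\dots,j_p\ \text{distinct}}x_{j_1}^{\lambda_1}\cdots x_{j_p}^{\lambda_p}.
\]
These functions extend continuously to $\sk$, and their linear span $\Fc$ is dense in $C(\sk)$, see \cite[\S2 and \S5.1]{Pe}. This gives the following form of the Kingman theorem \cite{Ki}. \emph{Random elements of $\nabla^m$ converge in law to a random element of $\nabla^m$ if, for every $r$, the corresponding $m$-tuples of partitions of $[r]$ converge in law.} For $x$ with law $\PD$, the partition of $[r]$ is distributed as the cycle partition of a uniform element of $\Sy_r$.

\subsection{Samples}\label{s1.2}
Fix $d\ge1$ and write $\Z_d=\Z/d\Z$. For a finite set $J$, let $W_J$ be the group of permutations of $J\times\Z_d$ of the form
\[
\xi(j,y)=(\bar\xi(j),\,y+y_j),\qquad \bar\xi\in\Sy_J,\quad y_j\in\Z_d.
\]
We call the $y_j$ the \emph{labels} of $\xi$. They are needed only for proper powers. The elements with zero labels form a copy of $\Sy_J$. Put $W_N=W_{[N]}$.

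Let $\Pi$ be a permutation of a finite set $S$ with a distinguished subset $S_0$, and let $(e_j)_{j\in J}$ be distinct elements of $S$, called \emph{marks}. The \emph{sample} of $\Pi$ at these marks is the following element $\xi\in W_J$. Take the least $p\ge1$ for which $\Pi^pe_j$ is a mark, say $e_{j'}$. Set $\bar\xi(j)=j'$, and let $y_j$ be the number of elements of $S_0$ among $\Pi e_j,\dots,\Pi^pe_j$, modulo $d$. If the marks are not distinct, the sample is the identity by convention. For permutations of $[n]$ we always take $S_0=[n]$.

Forgetting the last mark corresponds to the \emph{down map} $W_N\to W_{N-1}$. If $\bar\xi$ fixes $N$, this map deletes $N$. Otherwise it removes $N$ from its cycle and adds its label to the label of its predecessor.

Let $\pi_1,\dots,\pi_m$ be random elements of $\Sy_n$, and let $\Nb=(N_1,\dots,N_m)$. Sample each $\pi_s$ at $N_s$ uniform points, all chosen independently of each other and of the permutations. Denote by $\mu^{(n)}_\Nb$ the resulting law on $W_\Nb=\prod_sW_{N_s}$. A family of laws $\{\mu_\Nb\}$ is \emph{coherent} if it is consistent with the down maps in each coordinate.

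\begin{lemma}\label{l1.1}
If $\mu_\Nb^{(n)}\to\mu_\Nb$ for all $\Nb$ along a subsequence, then $\{\mu_\Nb\}$ is coherent, and each $\mu_\Nb$ is invariant under conjugation in $W_\Nb$.
\end{lemma}
\begin{proof}
The marks of each permutation are distinct with probability $1-O(1/n)$, which gives coherence. Renumbering the marks conjugates the sample by an element of $\prod_s\Sy_{N_s}$. Replacing one mark $e_j$ of $\pi_s$ by $\pi_s(e_j)$ does not change the joint law of the permutations and the marks. If the old marks are distinct and so are the new ones, this replacement conjugates the sample by the element with trivial permutation and a single label $1$ at $j$. Elements of these two kinds generate $W_\Nb$.
\end{proof}

\begin{lemma}\label{l1.2}
Suppose that $\mu_\Nb^{(n)}$ tends to the uniform law for every $\Nb$. If $d_1,\dots,d_m$ divide $d$, then $\bigl(x(\pi_s^{d_s})\bigr)_{s\le m}$ converges in law to $\PD_{d_1}\otimes\dots\otimes\PD_{d_m}$.
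\end{lemma}
\begin{proof}
The $m$ limiting samples are independent, and they remain uniform when their labels are reduced modulo $d_s$. So it suffices to identify the limiting partition of $[r]$ for one permutation $\pi$ and the exponent $d$.

Distinct marks $e_j,e_{j'}$ lie on the same cycle of $\pi^d$ exactly when $(j,0)$ and $(j',0)$ lie on the same cycle of the sample $\xi$. Let $\xi\in W_r$ be uniform. Then $\bar\xi$ is uniform and the labels are independent and uniform. For a cycle $(j_1\dots j_p)$ of $\bar\xi$ put $z_q=y_{j_1}+\dots+y_{j_{q-1}}$ and $U=z_{p+1}$. The variables $z_2,\dots,z_p,U$ are independent and uniform, and $z_1=0$. The points $(j_q,0)$ and $(j_{q'},0)$ are on the same cycle of $\xi$ exactly when $z_q\equiv z_{q'}$ modulo $\gcd(U,d)$.

Hence each block of the cycle partition of $\bar\xi$ is subdivided as if its elements chose independently and uniformly among $\gcd(U,d)$ classes. This is the partition drawn from $\PD_d$, and the Kingman theorem applies.
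\end{proof}

\subsection{The down operator}\label{s1.3}
The following criterion will identify the limit.

\begin{prop}\label{p1.3}
Let $\{\mu_\Nb\}$ be a coherent family of conjugation invariant laws. Suppose that for every $M$ there is $\Nb$, with all $N_s\ge M$, having the following property: for each $s$, the law $\mu_\Nb$ is invariant under right multiplication by some element of $\Sy_{N_1}\times\dots\times\Sy_{N_m}$ whose $s$th component is not the identity. Then all the $\mu_\Nb$ are uniform.
\end{prop}
\begin{proof}
{\bf1.} Take $M\ge5$ and the corresponding $\Nb$. The elements that preserve $\mu_\Nb$ under right multiplication form a subgroup, which is normal because $\mu_\Nb$ is conjugation invariant.

Fix $s$. The commutator of the given element with a suitable element of $\Sy_{N_s}$ is a nontrivial even permutation in the $s$th coordinate and is trivial in the others. So the subgroup contains the alternating group of the $s$th coordinate. Commutators of even permutations with pure labels generate all label vectors of sum zero. It follows that the density of $\mu_\Nb$ with respect to the uniform law depends only on the sign and the total label in each coordinate.

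This density is therefore a linear combination of the $(2d)^m$ products of characters
\[
\omega_{a,\zeta}(\xi)=(\operatorname{sgn}\bar\xi)^a\,\zeta^{\sum_jy_j},\qquad a\in\{0,1\},\quad\zeta^d=1.
\]
The coefficient of the trivial character is $1$, and every coefficient has modulus at most $1$.

{\bf2.} For $N\ge2$, an element of $W_{N-1}$ has $Nd$ preimages in $W_N$. In $d$ of them the point $N$ is fixed and has an arbitrary label. In the other $(N-1)d$ it is inserted into a cycle, which reverses the sign and keeps the total label. The down operator on densities is averaging over preimages, so it acts by
\[
\omega_{a,\zeta}\longmapsto\frac{\mathbf 1_{\zeta=1}+(-1)^a(N-1)}{N}\;\omega_{a,\zeta}.
\]
For a nontrivial character the factor has modulus at most $(N-1)/N$.

{\bf3.} Fix $\Nb'$ and take $M\ge\max_sN_s'$. In going down from $\Nb$ to $\Nb'$ these factors telescope. Thus the density of $\mu_{\Nb'}$ differs from $1$ by at most $(2d)^m\max_sN'_s/M$. Now let $M\to\infty$.
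\end{proof}

\section{Strands and the regluing chain}\label{s2}
Until \S\ref{s4.2} we fix a free model $\rho$ and an admissible family $u_1,\dots,u_m$.

\subsection{Strands}\label{s2.1}
By conjugation invariance we may write
\[
\rho_i(g)=\psi_i^{-1}\varphi_i(g)\psi_i.
\]
Here $\varphi=(\varphi_i)$ has the law of $(\rho_i)$, and the $\psi_i$ are uniform elements of $\Sy_n$, independent of each other and of $\varphi$. We think of $\psi_i$ as gluing a set $V=[n]$ of \emph{vertices} to the set of \emph{points} on which $\varphi_i$ acts.

Conjugation does not affect cycle lengths. So we may assume that each $u_s$ is a product $g_{\ell}\cdots g_1$ of $\ell=\ell_s\ge2$ nontrivial elements of the factors, with cyclically adjacent letters in different factors. Let $T_s$ be the cyclically ordered set of positions in $u_s$, and let $T$ be the disjoint union of the $T_s$. For $t\in T$ denote the letter by $g_t$ and the index of its factor by $i(t)$. Then $i(t)\ne i(t+1)$. We write $\varphi(g_t)$ for $\varphi_{i(t)}(g_t)$.

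A \emph{segment} is a pair $(t,a)\in S:=T\times[n]$. We picture it as running from the point $a$ to the point $\varphi(g_t)a$ of the factor $i(t)$. The segments with a given $t$ form a \emph{layer}. For $v\in V$ put
\[
e_t(v)=\bigl(t,\varphi(g_t)^{-1}\psi_{i(t)}v\bigr),\qquad o_t(v)=\bigl(t+1,\psi_{i(t+1)}v\bigr).
\]
These are the segment of layer $t$ arriving at $v$ and the segment of layer $t+1$ leaving $v$. Define a permutation $\Pi$ of $S$ by $\Pi e_t(v)=o_t(v)$. Its cycles are the \emph{strands}.

Let $S_0$ be the union of the first layers of the $m$ words. A \emph{round} of $u_s$ consists of $\ell_s$ consecutive segments of a strand, beginning in its first layer. The rounds of $u_s$ are indexed by their starting vertices, and the round from $v$ is followed by the round from $\rho(u_s)v$. Thus a cycle of $\rho(u_s)$ of length $L$ corresponds to a strand of $L$ rounds.

\subsection{The action of the chain on samples}\label{s2.2}
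Fix a factor $i$. A step of the \emph{regluing chain} picks independent uniform vertices $v_1,v_2$ and replaces $\psi_i$ by $\psi_i\tau$, where $\tau$ exchanges $v_1$ and $v_2$. In other words, it conjugates $\rho_i$ by $\tau$. The chain is reversible with respect to the law of $(\varphi,\psi)$.

Take $M\ge2$, and let $v_3,\dots,v_M$ be further independent uniform vertices. Put $J=T\times[M]$ and $J_s=T_s\times[M]$. Let $\xi\in\prod_sW_{J_s}$ be the sample of $\Pi$ at the marks $e_t(v_p)$, $(t,p)\in J$. Primes will denote objects after the step.

Let $\kappa$ be the product of the transpositions $\bigl((t,1)\,(t,2)\bigr)$ over all $t$ with $i\in\{i(t),i(t+1)\}$. Let $\eta$ be the same product over all $t$ with $i(t)=i$.

\begin{lemma}\label{l2.1}
Suppose that $v_1,\dots,v_M$ are distinct. Then the sample of $\Pi'$ at the old marks is $\xi\kappa$, and $\xi'=\eta^{-1}\xi\kappa\eta$.
\end{lemma}
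\begin{proof}
We have $e_t'=e_t\circ\tau$ if $i(t)=i$, and $o'_t=o_t\circ\tau$ if $i(t+1)=i$. The remaining maps do not change, and the two conditions cannot hold for the same $t$. On layer $t$ the permutation $\Pi'$ equals $o_t'\circ(e_t')^{-1}$. Hence $\Pi'$ is obtained by first permuting the old marks according to $\kappa$ and then applying $\Pi$. This gives the first claim. The new marks are the old ones renumbered by $\eta$, which gives the second.
\end{proof}

\section{Colorings of strands}\label{s3}
The marks $e_t(v)$, $t\in T$, are all determined by the single vertex $v$. We show that they nevertheless behave like independent marks.

Fix a finite set $\Kc$ of colors and permutations $\vartheta_t$ of $\Kc$, $t\in T$. A \emph{coloring} is a map $\chi\colon S\to\Kc$. A \emph{break} of $\chi$ is a segment $e$, in layer $t$ say, with $\chi(\Pi e)\ne\vartheta_t\chi(e)$. Call $\chi$ \emph{$\eps$-independent} if, for uniform $v\in V$, the law of $(\chi(e_t(v)))_{t\in T}$ is within $\eps$ of the product of its marginals.

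\begin{prop}\label{p3.1}
For every $\eps>0$ there is $\delta>0$ such that, with probability tending to one, all colorings with at most $\delta n$ breaks are $\eps$-independent.
\end{prop}

The Proposition covers all colorings at once, so it applies to colorings that depend on $\Pi$. We deduce it from two lemmas. Throughout, $H$ denotes entropy and $I$ mutual information, and constants $C$ depend only on the words and on $\Kc$.

\subsection{Counting colorings}\label{s3.1}
Let $\Ec=T\times\{-,+\}$ be the set of \emph{ends}, where $(t,-)$ stands for the start of a segment of layer $t$ and $(t,+)$ for its finish. For $h=(t,\pm)$ put $i(h)=i(t)$ and $\bar h=(t,\mp)$. Also put
\[
\gamma_{(t,-)}=g_t,\qquad\gamma_{(t,+)}=g_t^{-1}.
\]
The segment that has its end $h$ at a point $a$ has its end $\bar h$ at $\varphi(\gamma_h)a$. Write
\[
\Ec_i=\{h\colon i(h)=i\},\qquad \Ec_\gamma=\{h\colon\gamma_h=\gamma\},\qquad D_i=\{\gamma_h\colon h\in\Ec_i\}.
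\]
The map $h\mapsto\bar h$ is a bijection from $\Ec_\gamma$ to $\Ec_{\gamma^{-1}}$.

A point $a$ of the factor $i$ is \emph{good} if $a$ and the points $\varphi_i(\gamma)a$, $\gamma\in D_i$, are all distinct. Any other point is fixed by one of finitely many nontrivial elements of $G_i$. So the total number $b_n$ of points that are not good is $o(n)$ in probability.

Given a coloring, the \emph{star} $Y^i(a)\in\Kc^{\Ec_i}$ records, for each $h\in\Ec_i$, the color of the segment whose end $h$ is at $a$. The stars do not depend on $\psi$. The \emph{star type} of the factor $i$ is the law of $Y^i(a)$ for uniform $a$.

For a law $Q$ of a vector $(Y_h)_{h\in\Ec_i}$ and for $B\subset D_i$, write $Y[B]=(Y_h\colon\gamma_h\in B)$ and $B^c=D_i\setminus B$. Put
\[
\Delta_i(Q)=\sum_{B\subset D_i}q(B)\,I\bigl(Y[B];Y[B^c]\bigr),\qquad q(B)=\frac{|B|!\,|B^c|!}{(|D_i|+1)!}.
\]

\begin{lemma}\label{l3.2}
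The number of colorings of the segments of the factor $i$ with star type $Q$ is at most
\[
\exp\Bigl(\frac n2\bigl(H(Q)-\Delta_i(Q)\bigr)+Cb_n\Bigr).
\]
\end{lemma}
\begin{proof}
Assume that such colorings exist, and let $\chi$ be uniform among them. The logarithm of their number is $H(\chi)$.

Fix a linear order on the points, and let $B_a$ consist of those $\gamma\in D_i$ for which $\varphi_i(\gamma)a$ precedes $a$. The stars determine $\chi$, and the stars preceding $a$ determine $Y^i(a)[B_a]$. By the chain rule,
\[
H(\chi)\le\sum_aH\bigl(Y^i(a)[B_a^c]\bigm|Y^i(a)[B_a]\bigr).
\]
Average this inequality over all orders. For a good point $a$, the event $B_a=B$ has probability $q(B)$. All terms are bounded, so using the same weights for the remaining points costs at most $Cb_n$.

Conditional entropy is concave in the joint law, and the average over $a$ of the laws of $Y^i(a)$ is $Q$. Therefore
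\[
H(\chi)\le n\sum_Bq(B)\,H_Q\bigl(Y[B^c]\bigm|Y[B]\bigr)+Cb_n.
\]
It remains to use $\sum_Bq(B)=1$, $q(B)=q(B^c)$, and the identity
\begin{equation}\label{e1}
H(X|X')+H(X'|X)=H(X,X')-I(X;X').\qedhere
\end{equation}
\end{proof}

The \emph{type} of a coloring is the law $P$, for uniform $v\in V$, of the vector $Y=(Y_h)_{h\in\Ec}$ formed by all the stars $Y^i(\psi_iv)$. Thus
\[
Y_{(t,+)}=\chi(e_t(v)),\qquad Y_{(t+1,-)}=\chi(o_t(v)).
\]
The marginal $P_i$ of $P$ on $\Ec_i$ is the star type of the factor $i$. Since $a\mapsto\varphi(\gamma)a$ is a bijection, every type has the following symmetry:
\begin{equation}\label{e2}
(Y_h)_{h\in\Ec_\gamma}\ \text{ and }\ (Y_{\bar h})_{h\in\Ec_\gamma}\ \text{ have the same law, for each }\gamma.
\end{equation}

For any law $P$ on $\Kc^\Ec$ put
\[
\Phi(P)=H(P)-\frac12\sum_iH(P_i)-\frac12\sum_i\Delta_i(P_i).
\]
We claim that, given $\varphi$,
\begin{equation}\label{e3}
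\mathbb E\,\#\{\text{colorings of type }P\}\le\exp\bigl(n\Phi(P)+Cb_n+C\log(n+1)\bigr).
\end{equation}
Indeed, fix a coloring with star types $P_i$. The sequences $(Y^i(\psi_iv))_{v\in V}$ are independent for different $i$, and each is uniform among the sequences with empirical law $P_i$. The number of sequences of length $n$ with a realizable empirical law $Q$ lies between $(n+1)^{-C}e^{nH(Q)}$ and $e^{nH(Q)}$. So the type equals $P$ with probability at most $(n+1)^C\exp\bigl(nH(P)-n\sum_iH(P_i)\bigr)$. Multiplying by the bounds of Lemma \ref{l3.2} gives \eqref{e3}.

\subsection{The case of equality}\label{s3.2}
The next lemma is the only place where the assumptions on powers and on conjugacy among the $u_s^{\pm1}$ are used.

\begin{lemma}\label{l3.3}
Let $P$ satisfy \eqref{e2}, and suppose that $Y_{(t+1,-)}=\vartheta_tY_{(t,+)}$ almost surely for all $t$. Then $\Phi(P)\le0$. If $\Phi(P)=0$, then the variables $Z_t:=Y_{(t,+)}$, $t\in T$, are mutually independent.
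\end{lemma}
\begin{proof}
{\bf1.} Put $c(t,+)=c(t+1,-)=t$. For an end $h$, let $h^*$ be the other end with the same value of $c$. The variables $Y_h$ and $Z_{c(h)}$ determine each other. Since $i(t)\ne i(t+1)$, the map $c$ is injective on each $\Ec_i$. Put $T^i=c(\Ec_i)$ and $T^{ij}=T^i\cap T^j$ for $i\ne j$. The sets $T^{ij}$, $i<j$, partition $T$. Writing $Z_A=(Z_t)_{t\in A}$, we have $H(P)=H(Z_T)$ and $H(P_i)=H(Z_{T^i})$.

Choose a linear order $\prec$ on the factors, and let
\[
A_i^+=\bigcup_{j\succ i}T^{ij},\qquad A_i^-=\bigcup_{j\prec i}T^{ij}.
\]
The sets $A_i^+$ partition $T$, and $A_i^-\subset\bigcup_{j\prec i}A_j^+$. Hence
\begin{equation}\label{e4}
H(Z_T)=\sum_iH\bigl(Z_{A_i^+}\bigm|Z_{A_j^+},\,j\prec i\bigr)\le\sum_iH\bigl(Z_{A_i^+}\bigm|Z_{A_i^-}\bigr).
\end{equation}
Adding the same inequality for the reversed order and using \eqref{e1}, we obtain
\begin{equation}\label{e5}
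2H(P)\le\sum_iH(P_i)-\sum_iI\bigl(Z_{A_i^+};Z_{A_i^-}\bigr).
\end{equation}
So $\Phi(P)\le0$.

From now on assume that $\Phi(P)=0$. Then every $\Delta_i(P_i)$ vanishes. Moreover, for every order, \eqref{e4} is an equality term by term and the mutual informations in \eqref{e5} vanish.

{\bf2.} Call $A\subset T$ \emph{split} if $Z_A$ is independent of $Z_{T\setminus A}$. If $A$ is split and $A'\subset A$, then $A'$ is split exactly when $Z_{A'}$ is independent of $Z_{A\setminus A'}$. In particular, the intersection of two split sets is split. So the split sets form a Boolean algebra, and we must show that its atoms are singletons.

Take an order whose last two elements are $i\prec j$. Then $A_i^+=T^{ij}$, and the preceding sets $A^+$ cover $T\setminus T^{ij}$. The equalities of step {\bf1} give
\[
H\bigl(Z_{T^{ij}}\bigm|Z_{T\setminus T^{ij}}\bigr)=H\bigl(Z_{A_i^+}\bigm|Z_{A_i^-}\bigr)=H(Z_{T^{ij}}).
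\]
Thus every $T^{ij}$ is split, and hence so is every $T^i$. Since $\Delta_i(P_i)=0$, the vector $Y[\{\gamma\}]$ is independent of $Y[D_i\setminus\{\gamma\}]$ for each $\gamma\in D_i$. Therefore every $c(\Ec_\gamma)$ is split as well.

{\bf3.} Write $h\approx h'$ if $i(h)=i(h')$ and $c(h),c(h')$ belong to the same atom. We claim that
\begin{equation}\label{e6}
h\approx h'\quad\Longrightarrow\quad h^*\approx(h')^*,\quad\gamma_h=\gamma_{h'},\quad\bar h\approx\overline{h'}.
\end{equation}
The first conclusion holds because $c(h)$ and $c(h')$ lie in the same $T^{ij}$. The second holds because the sets $c(\Ec_\gamma)$ are split.

For the third, let $\gamma=\gamma_h$ and $A\subset\Ec_\gamma$. The set $c(A)$ is split exactly when $Y_A$ is independent of $Y_{\Ec_\gamma\setminus A}$. By \eqref{e2}, this happens exactly when $Y_{\bar A}$ is independent of $Y_{\Ec_{\gamma^{-1}}\setminus\bar A}$, that is, when $c(\bar A)$ is split. A split set separating $c(\bar h)$ from $c(\overline{h'})$ may be intersected with $c(\Ec_{\gamma^{-1}})$. It would then produce a split set separating $c(h)$ from $c(h')$. This proves \eqref{e6}.

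{\bf4.} The map $h\mapsto(\bar h)^*$ sends $(t,-)$ to $(t+1,-)$ and $(t,+)$ to $(t-1,+)$. Iterating it and recording the letters $\gamma$, we attach to each end an infinite sequence:
\[
(t,-)\mapsto(g_t,g_{t+1},g_{t+2},\dots),\qquad(t,+)\mapsto(g_t^{-1},g_{t-1}^{-1},g_{t-2}^{-1},\dots).
\]
By \eqref{e6}, equivalent ends have equal sequences.

For $t\in T_s$ the least period of either sequence is $\ell_s$, since $u_s$ is not a proper power. The product over one period, from right to left, is conjugate to $u_s$ in the first case and to $u_s^{-1}$ in the second. By admissibility the sequence determines $s$ and the sign, and then it determines $t$. Hence $h\approx h'$ implies $h=h'$.

Finally, let $t,t'$ lie in one atom. They belong to a common $T^i$, so $t=c(h)$ and $t'=c(h')$ with $h,h'\in\Ec_i$. Then $h\approx h'$, and therefore $t=t'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3.1}]
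Let $\mathcal P_\delta$ be the set of laws $P$ on $\Kc^\Ec$ such that \eqref{e2} holds,
\[
\sum_{t\in T}P\bigl(Y_{(t+1,-)}\ne\vartheta_tY_{(t,+)}\bigr)\le\delta,
\]
and the law of $(Y_{(t,+)})_{t\in T}$ is at distance at least $\eps$ from the product of its marginals. These sets are compact and decrease to $\mathcal P_0$ as $\delta\downarrow0$. The function $\Phi$ is continuous, and it is negative on $\mathcal P_0$ by Lemma \ref{l3.3}. So there are $\delta,c_0>0$ with $\Phi\le-c_0$ on $\mathcal P_\delta$.

A coloring with at most $\delta n$ breaks that is not $\eps$-independent has its type in $\mathcal P_\delta$. There are at most $(n+1)^C$ types. By \eqref{e3}, the conditional probability, given $\varphi$, that such a coloring exists is at most $\exp(-c_0n+Cb_n+C\log(n+1))$. This tends to zero in probability.
\end{proof}

\section{Convergence of the samples}\label{s4}
\subsection{Comparison with independent marks}\label{s4.1}
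Fix $d$ and $M$, and let $\xi$ be the sample defined in \S\ref{s2.2}. Let $\widetilde\xi\in\prod_sW_{J_s}$ be obtained by sampling each $\rho(u_s)$ at independent uniform vertices indexed by $J_s$, as in \S\ref{s1.2}.

\begin{prop}\label{p4.1}
The distance between the conditional laws of $\xi$ and $\widetilde\xi$, given $(\varphi,\psi)$, tends to zero in probability.
\end{prop}
\begin{proof}
{\bf1.} Fix $\beta,\eps>0$ and let $n$ be large. Call a strand \emph{long} if it has more than $\beta n$ rounds. Cut each long strand into as few \emph{arcs} as possible, each made of at most $\beta n$ consecutive rounds. This produces at most $3/\beta$ arcs for each word.

Sort the other strands of each word by their number of rounds modulo $d$. Within each residue class, collect strands into a \emph{group} until it has more than $\beta n$ rounds, and then begin a new group. This produces at most $1/\beta+d$ groups for each word, each with at most $2\beta n$ rounds. Arcs and groups together will be called \emph{pieces}.

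Color a segment in a group by the number of its group. Color a segment in an arc by the number of its arc, together with the position of its round within that arc, modulo $d$. We may use a color set $\Kc$ depending only on $\beta,d,m$. If $t$ is the last position of a word, let $\vartheta_t$ add $1$ to the residue in each arc color and fix the group colors. Otherwise let $\vartheta_t$ be the identity.

Breaks occur only at the ends of arcs, so there are at most $3m/\beta$ of them. By Proposition \ref{p3.1}, this coloring is $\eps$-independent with probability tending to one. Fix $(\varphi,\psi)$ for which this holds.

{\bf2.} If marks lie in pairwise different pieces, then their colors determine the sample of $\Pi$. Indeed, a mark in a group is alone on its strand, so it is a fixed point whose label is the residue of the group. For marks in arcs, the cyclic order of the arcs determines the permutation. The label of such a mark is the number of rounds from its round to that of the next mark. Modulo $d$, this is determined by the lengths of the arcs and the two recorded positions.

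{\bf3.} Let $\widehat\xi$ be the sample of $\Pi$ at independent marks, where the mark indexed by $(t,p)$ is uniform in layer $t$. Each $e_t(v_p)$ is also uniform in layer $t$, and the vertices $v_p$ are independent. So the two color vectors can be coupled to agree with probability at least $1-M\eps$.

A uniform segment of a layer falls in a given piece with probability at most $2\beta$. Hence two of the independent marks share a piece with probability at most $\beta|J|^2$. The colors determine whether this happens. By step {\bf2}, the laws of $\xi$ and $\widehat\xi$ are within $M\eps+\beta|J|^2$ of each other.

{\bf4.} The independent marks lie in independent uniform rounds, and these rounds are distinct with probability $1-O(1/n)$. On that event, $\widehat\xi$ is the sample of the permutations $\rho(u_s)$ at the starting vertices of the rounds. So the laws of $\widehat\xi$ and $\widetilde\xi$ are within $O(1/n)$. Since $\beta$ and $\eps$ are arbitrary, the Proposition follows.
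\end{proof}

\subsection{Proof of the Main theorem}\label{s4.2}
We begin with part (3). Let $d$ be a common multiple of $d_1,\dots,d_m$, and put $\pi_s=\rho(u_s)$. Take any subsequence along which all the laws $\mu^{(n)}_\Nb$ converge. By Lemma \ref{l1.1}, the limits $\mu_\Nb$ are coherent and conjugation invariant.

Fix $M\ge2$, let $\Nb=(\ell_1M,\dots,\ell_mM)$, and identify $J_s$ with $[\ell_sM]$. By Proposition \ref{p4.1}, the law of $\xi$ converges to $\mu_\Nb$. Given $s$, choose a factor $i$ that occurs in $u_s$ and make one step of the regluing chain for this factor. The step preserves the joint law of $(\varphi,\psi,v_1,\dots,v_M)$, so $\xi'$ has the same law as $\xi$.

By Lemma \ref{l2.1}, $\xi'=\eta^{-1}\xi\kappa\eta$ with probability $1-O(1/n)$. Passing to the limit and using conjugation invariance, we find that $\mu_\Nb$ is invariant under right multiplication by $\kappa$. The $s$th component of $\kappa$ is not the identity. So Proposition \ref{p1.3} applies, and all the limits $\mu_\Nb$ are uniform. The subsequence was arbitrary, and Lemma \ref{l1.2} now gives part (3).

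For parts (1) and (2), let $F_{2k}$ have generators $a_1,b_1,\dots,a_k,b_k$, and regard it as a free product of $2k$ infinite cyclic groups. Sending these generators to independent uniform permutations defines a free model, because the $p$th power of a uniform permutation has at most $|p|$ fixed points on average for $p\ne0$.

Let $\iota\colon F_k\to F_{2k}$ send the $j$th generator to $a_jb_j$. The permutations $\rho(a_jb_j)$ are independent and uniform. It therefore suffices to check that $\iota$ maps the given roots to an admissible family.

The map $\iota$ has a left inverse that kills all the $a_j$, and another that kills all the $b_j$. Hence it preserves non-conjugacy and the property of not being a proper power. For the same reason, the image of a nontrivial element is not conjugate into a factor. Finally, no nontrivial element of a free group is conjugate to its inverse. This completes the proof.\qed

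\section{The limiting chain and degenerate words}\label{s5}
\subsection{The chain in the simplex}\label{s5.1}
As in \cite{Pe}, the finite transition operators have a limit on $\Fc$. Represent $x\in\nabla$ by disjoint oriented circles of lengths $x_j$. Cut the circles at two independent uniform points and reconnect the ends in the other orientation preserving way. This either splits one circle or merges two. Let $K$ be the transition operator of the resulting split--merge chain on $\nabla$.

\begin{prop}\label{p5.1}
Let $u$ be admissible and cyclically reduced, with $r/2$ letters from the factor $G_i$. Let $\rho'$ be obtained from a free model $\rho$ by one regluing step for this factor. For every $F\in\Fc$ we have $K^rF\in\Fc$, and
\[
\mathbb E\bigl[F(x(\rho'(u)))\bigm|\rho\bigr]-(K^rF)\bigl(x(\rho(u))\bigr)\longrightarrow0\quad\text{in probability.}
\]
\end{prop}
\begin{proof}
It suffices to take $F=\m_\lambda$ and $d=1$. Put $q=|\lambda|$. Place $2r+q$ independent uniform marks on the circles, and let $\alpha$ be the permutation sending each mark to the next one. Reconnecting at two marks multiplies $\alpha$ by their transposition, and leaves the other marks independent and uniform on the new circles.

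Hence $K^rF(x)$ is the probability that $\alpha$, multiplied on the right by $r$ disjoint transpositions of the first $2r$ marks, induces a prescribed partition with block sizes $\lambda$ on the last $q$ marks. The probability of each value of $\alpha$ is a constant multiple of some $\m_\nu(x)$, so $K^rF\in\Fc$.

Now take $M=q+2$ in \S\ref{s2.2}. The old marks $e_1(v_3),\dots,e_1(v_M)$ are uniform in the first layer, and independent of each other and of $\Pi'$. By Lemma \ref{l2.1}, the conditional expectation of $F(x(\rho'(u)))$ given $(\varphi,\psi)$ is, up to $O(1/n)$, the probability that $\xi\kappa$ induces the prescribed partition on these marks. Here $\kappa$ is a product of $r$ disjoint transpositions of other marks.

By Proposition \ref{p4.1} we may replace $\xi$ by $\widetilde\xi$. Restricted to the $2r+q$ relevant marks, $\widetilde\xi$ has the law of $\alpha$ for $x=x(\rho(u))$, up to $O(1/n)$. This proves the claim.
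\end{proof}

\subsection{Degenerate words}\label{s5.2}
None of the conditions of admissibility can simply be dropped. If $u$ lies in a factor, its cycle lengths are dictated by the law of $\rho_i$. Proper powers lead to the measures $\PD_d$. Conjugate or mutually inverse words have identical cycle lengths.

For a word conjugate to its own inverse, take $\Gamma=\Z_2*\Z_2$ with $n$ even, and let the generators $a,b$ act as involutions without fixed points. Each alternating cycle of the two matchings gives two cycles of $\rho(ab)$ of equal length. Thus $x_1=x_2$ identically, and the limit cannot be $\PD$.

\begin{note}
Part (3) allows $G_i=\Z$ with any conjugation invariant permutation having $o(n)$ cycles, for instance a uniform $n$-cycle. It also allows $\Gamma=\Z_2*\Z_3\cong\mathrm{PSL}_2(\Z)$, with $6\mid n$ and both factors acting freely. The product of the two generators then describes the faces of a random cubic map, which is the cubic case of \cite{Ga}. The Main theorem gives the same Poisson--Dirichlet law for every element of infinite order that is neither a proper power nor conjugate to its inverse.
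\end{note}

\end{document}
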